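# Near-optimal lower bounds for monotone circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a monotone function on $N$ bits that is computable in polynomial time but requires monotone circuits of size $2^{N/(\log N)^{O(1)}}$. The best previous bound for an explicit function was $2^{N^{1/2-o(1)}}$. We also show that $k$-Clique on $n$ vertices requires monotone size $2^{k/(\log k)^{O(1)}}$ for all $k\le n/2$. Both bounds hold for monotone real circuits. The same method gives 3-CNF formulas of size $N$ whose cutting planes refutations need $2^{N/(\log N)^{O(1)}}$ lines.

## 1. Introduction

### 1.1 Previous results

Göös and Pitassi [GP18] raised the best monotone *depth* lower bound for an explicit $N$-variable function from $\Omega(\sqrt N)$ to $\Omega(N/\log N)$. They also proved nearly linear rank bounds for proof systems such as cutting planes. Pitassi and Robere [PR17] later obtained depth $\Omega(N)$. These results give size bounds only for formulas and tree-like proofs.

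For monotone *circuits*, the exponent has not passed $\sqrt N$.

* **Functions in NP.** After Razborov [Raz85] and Alon and Boppana [AB87], Andreev [And87] and Harnik and Raz [HR00] reached $2^{N^{1/3-o(1)}}$. The record is $2^{N^{1/2-o(1)}}$, due to Cavalar, Kumar and Rossman [CKR22].
* **Functions in P.** Tardos [Tar88] proved the first exponential bound. The record is $2^{N^{1/3-o(1)}}$ [dRV25]. See [CFMSY26] for a recent account, in which even reaching exponent $1/2$ is left open.
* **Clique on $n$ vertices.** The best exponent is about $\sqrt n$ [BM25, dRV25]; see also [Rao26].
* **Cutting planes.** Pudlák [Pud97] proved the first exponential bound. Nearly exponential bounds in the number of variables are known for random CNFs of logarithmic width with polynomially many clauses [HP17, FPPR22]. To our knowledge, all previous bounds in terms of the formula size $N$ have the form $2^{N^\delta}$ with a constant $\delta<1$.

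### 1.2 New results

A *monotone real circuit* has Boolean inputs, and each gate applies to two earlier nodes a function $\mathbb R^2\to\mathbb R$ that is nondecreasing in both arguments. It *accepts* if its output is at least $1$ and *rejects* otherwise. Its size is the number of gates. Ordinary AND/OR circuits are a special case. Logarithms are to base 2, and $c$ denotes an absolute constant in the next three theorems.

**Theorem 1.** There is a polynomial-time computable family of monotone functions $F_N:\{0,1\}^N\to\{0,1\}$ that requires monotone real circuits of size $2^{\Omega(N/\log^c N)}$.

**Theorem 2.** For $2\le k\le n/2$, deciding whether an $n$-vertex graph has a $k$-clique requires monotone real circuits of size $2^{\Omega(k/\log^c k)}$.

**Theorem 3.** For all large $N$ there is an unsatisfiable 3-CNF formula with at most $N$ variables and at most $N$ clauses whose cutting planes refutations have $2^{\Omega(N/\log^c N)}$ lines.

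The exponents in Theorems 1 and 3 are optimal up to polylogarithmic factors. So is the exponent in Theorem 2 when $k\ge n^{\Omega(1)}$. We do not reach $2^{\Omega(N)}$. Our unoptimised constant is $c=1323$, and the formulas in Theorem 3 are sampled at random.

All three theorems follow from one criterion. Graphs may have loops and parallel edges, so an edge has one or two ends. A vertex set $X$ *spans* the set $E(X)$ of edges with all their ends in $X$. For an integer $W$, a graph is **$W$-sparse** if $|E(X)|\le 2|X|$ whenever $|X|\le W$. A random set $\mathbf F$ is **$q$-spread** if
$$\Pr[T\subseteq \mathbf F]\le q^{|T|}\qquad\text{for every set }T.$$
We identify a Boolean input with its set of ones.

**Theorem 4 (criterion).** There is a constant $M_0$ such that the following holds. Let $G_A=(V_A,E)$ and $G_B=(V_B,E)$ be $W$-sparse graphs whose edges are indexed by the same set $E$. Write $E_A(\cdot)$ and $E_B(\cdot)$ for their spanned edge sets. Let
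$$M\ge\max(M_0,\,|V_A|+|V_B|),\qquad L=\lceil\log M\rceil,\qquad w=\lfloor W/(10^4L^2)\rfloor,$$
and assume $w\ge1$. Let $\mu_A$ and $\mu_B$ be $L^{-110}$-spread distributions on subsets of $V_A$ and $V_B$. Suppose a monotone real circuit with inputs indexed by $E$

* accepts $E_A(\mathbf U)$ with probability at least $1/2$ for $\mathbf U\sim\mu_A$, and
* rejects $E\setminus E_B(\mathbf Y)$ with probability at least $1/2$ for $\mathbf Y\sim\mu_B$.

Then the circuit has more than $2^{w-3}$ gates.

### 1.3 The idea

To prove a bound of $2^w$, the usual sunflower argument applies the spread lemma with failure probability about $2^{-w}$. This needs families that are roughly $1/w$-spread, which restricts $w$ to about $\sqrt N$. We apply the spread lemma only with inverse polylogarithmic failure probability.

A *witness* for a gate consists of a distribution of sets $U$ and a distribution of sets $Y$ that the gate separates. Both distributions are fixed on a small core and spread outside it. The fixed part of either one spans no edge that the other spans. Input variables have no witnesses, while the output has one.

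We go through the gates in order. At each gate we delete an $O(2^{-w})$ fraction of the sets $U$ and $Y$ so that no witness remains. There are three steps.

1. **Splitting.** A witness for a gate gives a slightly less spread witness for one of its children.
2. **Forgetting.** Witnesses with large cores can be mixed into a witness with a small core. If this fails, the minimax theorem gives a small set of inputs whose deletion destroys all of them.
3. **Restoring.** Enlarging the core makes one distribution much more spread. The other distribution must then avoid the edges of the new core. Using sparsity, we arrange this at a polylogarithmic cost in its spread.

Deleting exceptional inputs gate by gate goes back to [Raz85], and our top-down view of a gate follows [GGKS20]. Core extraction is a form of density restoration [GPW20]. The spread lemma was used for monotone bounds in [CKR22, LMMPZ22], and closure operators are standard in proof complexity [AR03]. The main new steps are Lemmas 8, 11 and 12.

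## 2. Tools

In Sections 2–7 we fix the data of Theorem 4 and assume that $M$ is sufficiently large. Random objects are written in bold. An *$r$-random* subset contains each element independently with probability $r$.

If $\Pr[T\subseteq\mathbf F]\le Cq^{|T|}$ for all $T$, where $C\ge1$, then $\mathbf F$ is $Cq$-spread. In particular, conditioning a $q$-spread set on an event of probability at least $1/C$ leaves it $Cq$-spread.

### 2.1 The spread lemma

Apart from the minimax theorem, the proof of Theorem 4 uses one external result. It follows from [FKNP21, Theorem 1.1], which builds on [ALWZ21].

**Spread lemma.** There is an absolute constant $C_0$ with the following property. Let $\mathbf F$ be a $q$-spread random subset of a set $\Omega$ with $|\Omega|\le M$. If $C_0q\log M\le r\le1$, then an $r$-random subset of $\Omega$ contains a member of $\operatorname{supp}\mathbf F$ with probability at least $1/2$.

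**Lemma 5.** Let $\mathbf F$ and $\Omega$ be as above.

(a) If $qL^2/4\le r\le 1$, an $r$-random subset of $\Omega$ contains a member of $\operatorname{supp}\mathbf F$ with probability at least $1-L^{-2}$.

(b) If $q\le L^{-2}$, a $\frac12$-random set $S\subseteq\Omega$ has the following property with probability at least $1-2L^{-2}$: there is an $L^2q$-spread distribution on the members of $\operatorname{supp}\mathbf F$ contained in $S$.

*Proof.* (a) Let $j=\lceil2\log L\rceil$. Since $r/j\ge C_0qL$, the spread lemma applies to each of $j$ independent $(r/j)$-random sets. Their union has density at most $r$.

(b) Let $\mathbf S'$ be an independent $(L^2q/2)$-random set, and apply (a) to $\mathbf S\cap\mathbf S'$. By Markov's inequality, for all but a $2L^{-2}$ fraction of the sets $S$, the set $S\cap\mathbf S'$ contains a member with probability at least $1/2$. Fix such an $S$, condition on this event, and select a contained member. It is a subset of the conditioned $\mathbf S'$, so it is $L^2q$-spread. ∎

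### 2.2 Closed sets and cores

Consider the disjoint union of $G_A$ and $G_B$, with vertex set $V=V_A\sqcup V_B$. It is $W$-sparse. For $X\subseteq V$, write $E_A(X)$ for $E_A(X\cap V_A)$, and similarly for $B$.

Call $K\subseteq V$ **closed** if every vertex outside $K$ is joined to $K$ by at most two edges. The smallest closed superset $\operatorname{cl}(X)$ of $X$ is obtained by repeatedly adding a vertex joined to the current set by at least three edges. This process acts separately on $V_A$ and $V_B$.

**Lemma 6.** (a) If $3|X|<W$, then $|\operatorname{cl}(X)|\le3|X|$.

(b) If $K$ is closed, $T\subseteq V\setminus K$ and $|T|\le W$, then $|E_A(K\cup T)\setminus E_A(K)|\le4|T|$. The same holds for $B$.

*Proof.* (a) After $2|X|+1$ additions, we would have $3|X|+1\le W$ vertices spanning at least $6|X|+3$ edges. This contradicts sparsity.

(b) At most $2|T|$ edges lie inside $T$, and at most $2|T|$ edges join $T$ to $K$. ∎

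**Lemma 7 (cores).** Let $s\ge1$ with $6s<W$, and let $0<q\le1$. Let $K_0$ be closed with $|K_0|\le s$. Let $\mathbf Z$ be a random subset of $V$ for which $\mathbf Z\cap K_0$ is constant. Then at least one of the following holds.

(a) There are sets $X\subseteq I\subseteq K$, with $K=\operatorname{cl}(K_0\cup X)$ and $|K|\le6s$, such that the event $\mathbf Z\cap K=I$ has positive probability and, conditioned on it, $\mathbf Z\setminus K$ is $q$-spread.

(b) There is a set $X$ with $|X|>s$ and $\Pr[X\subseteq\mathbf Z]\ge(q/64)^{|X|}$.

*Proof.* We maintain sets $X\subseteq I\subseteq K=\operatorname{cl}(K_0\cup X)$ with $|X|\le s$ and
$$\Pr[\mathbf Z\cap K=I]\ge q^{|X|}\,2^{-|K\setminus K_0|}.\tag{1}$$
Lemma 6(a) gives $|K|\le6s$. Initially $X=\emptyset$, $K=K_0$ and $I=\mathbf Z\cap K_0$.

If the current sets do not satisfy (a), there is a nonempty $T\subseteq V\setminus K$ with
$$\Pr[T\subseteq\mathbf Z\mid\mathbf Z\cap K=I]>q^{|T|}.$$
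Put $X'=X\cup T$. If $|X'|>s$, then $\Pr[X'\subseteq\mathbf Z]\ge q^{|X'|}2^{-6s}$, which gives (b).

Otherwise put $K'=\operatorname{cl}(K_0\cup X')$. On the event that $\mathbf Z\cap K=I$ and $T\subseteq\mathbf Z$, the set $\mathbf Z\cap K'$ takes at most $2^{|K'\setminus K|}$ values. Let $I'$ be the most likely one. Then (1) holds for $X',I',K'$. The process ends because $X$ grows at each step. ∎

## 3. Covering a spread family of small edge sets

A vertex set *covers* an edge set $D$ if it contains an end of every edge of $D$. Let $\partial D$ be the set of ends of edges in $D$. If $\mathbf D$ is spread, $\partial\mathbf D$ need not be: all the edges could share a vertex. Nevertheless, in a sparse graph a random vertex set covers some member of the family.

**Lemma 8.** Consider a graph on at most $M$ vertices in which $|E(X)|\le4|X|$ whenever $|X|\le W$. Let $\mathbf D$ be an $L^{-13}$-spread random edge set that always has size at most $W/2$. Then a $\frac12$-random vertex set covers some member of $\operatorname{supp}\mathbf D$ with probability at least $1-2/L$.

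*Proof.* Put $r=1/(4L)$. We repeatedly halve the size of the edge sets, using one $r$-random vertex set for each halving.

**One halving.** Let $1\le k\le W/2$. Suppose that $\mathbf D'$ always has size at most $k$ and satisfies
$$\Pr[F\subseteq\mathbf D']\le2L^{-13|F|}\qquad\text{for all }F.\tag{2}$$
Call an edge set $F$ a *kernel* of $\mathbf D'$ if, with probability at least $1-L^{-2}$, an $r$-random vertex set covers $D\setminus F$ for some $D\in\operatorname{supp}\mathbf D'$. Call a member of the support *bad* if it contains no kernel of size at most $k/2$. We claim that
$$\delta:=\Pr[\mathbf D'\text{ is bad}]\le4^{-k}.\tag{3}$$

Assume $\delta>0$. For a vertex set $X$ and a set $F\subseteq E(X)$, let $\mathcal E(X,F)$ be the event
$$\mathbf D'\text{ is bad},\qquad X\subseteq\partial\mathbf D',\qquad\mathbf D'\cap E(X)=F.$$
Choose $(X,F)$ to maximise
$$\Phi(X,F)=\Pr[\mathcal E(X,F)]\cdot L^{3|X|}\,2^{|E(X)|}.$$
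Since $\Phi(\emptyset,\emptyset)=\delta$, the chosen event has positive probability. In particular $|X|\le2k\le W$.

Let $T$ be a vertex set disjoint from $X$, and put $\Delta=|E(X\cup T)|-|E(X)|$. The event "$\mathcal E(X,F)$ and $T\subseteq\partial\mathbf D'$" is a union of $2^\Delta$ events of the form $\mathcal E(X\cup T,F')$. By maximality, each has probability at most $\Pr[\mathcal E(X,F)]\,L^{-3|T|}2^{-\Delta}$. Hence, conditioned on $\mathcal E(X,F)$, the set $\partial\mathbf D'\setminus X$ is $L^{-3}$-spread.

By Lemma 5(a), with probability at least $1-L^{-2}$ an $r$-random set contains $\partial D\setminus X$ for some $D$ in this event. It then covers $D\setminus F$, because each edge of $D\setminus F$ has an end outside $X$. So $F$ is a kernel. Since $F$ is contained in a bad set, $|F|>k/2$. Now (2) and sparsity give
$$\delta\le\Phi(X,F)\le2L^{-13k/2}\cdot L^{6k}\,2^{8k}=2\big(256/\sqrt L\big)^k\le4^{-k}.$$
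This proves (3).

**Iteration.** Let $\mathbf D_0=\mathbf D$, let $k_0$ be its maximum size, and put $k_{i+1}=\lfloor k_i/2\rfloor$. Sparsity gives $k_0\le4M$, so the first $\ell$ with $k_\ell=0$ satisfies $\ell\le2L$.

For $i<\ell$, obtain $\mathbf D_{i+1}$ by conditioning $\mathbf D_i$ on not being bad and selecting a contained kernel of size at most $k_{i+1}$. By (3), all the conditionings together increase containment probabilities by a factor of at most $\prod_{k\ge1}(1-4^{-k})^{-1}\le3/2$. Thus (2) holds at every stage. At the end, $\mathbf D_\ell=\emptyset$.

Now expose independent $r$-random sets in the order $\mathbf R_{\ell-1},\dots,\mathbf R_0$. Suppose the sets exposed before $\mathbf R_i$ cover some $F\in\operatorname{supp}\mathbf D_{i+1}$. This is trivially true at the start. Fix such an $F$. It is a kernel of $\mathbf D_i$, so with probability at least $1-L^{-2}$, adding $\mathbf R_i$ gives a cover of a member of $\operatorname{supp}\mathbf D_i$.

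The union of all the sets therefore covers a member of $\operatorname{supp}\mathbf D$ with probability at least $1-2/L$. Its density is at most $\ell r\le1/2$. ∎

## 4. Witnesses

Set
$$p=L^{-110},\qquad\alpha=L^{-54},\qquad\beta=\alpha/16,\qquad\gamma=\beta/L^2.$$
For large $L$,
$$4p\le\alpha,\qquad256\sqrt p\le\beta,\qquad128p\le\gamma.\tag{4}$$

For a node $f$ of the circuit, let $f_A(U)$ be its value on the input $E_A(U)$. Let $f_B(Y)$ be its value on the input $E\setminus E_B(Y)$.

A **position** is a pair $(K,I)$ with $K\subseteq V$ closed and $I\subseteq K$.

* A set $U\subseteq V_A$ **fits** it if $U\cap K=I\cap V_A$ and $E_A(U)\cap E_B(I)=\emptyset$.
* A set $Y\subseteq V_B$ **fits** it if $Y\cap K=I\cap V_B$ and $E_B(Y)\cap E_A(I)=\emptyset$.

A **domain** is a pair $(\mathcal A,\mathcal B)$ of families of subsets of $V_A$ and $V_B$, respectively.

**Definition.** An **$(s,a,b)$-witness** for $f$ on $(\mathcal A,\mathcal B)$ consists of a position $(K,I)$ with $|K|\le s$ and random sets $\mathbf U\in\mathcal A$ and $\mathbf Y\in\mathcal B$ such that:

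1. $\mathbf U$ and $\mathbf Y$ always fit $(K,I)$;
2. $\mathbf U\setminus K$ is $a$-spread and $\mathbf Y\setminus K$ is $b$-spread;
3. $f_A(U)>f_B(Y)$ for all $U\in\operatorname{supp}\mathbf U$ and $Y\in\operatorname{supp}\mathbf Y$.

We allow $s=\infty$. Shrinking the domain never creates a witness.

**Lemma 9 (inputs).** An input variable has no $(s,a,b)$-witness with $a,b<1$.

*Proof.* Let the variable have index $e$. Condition 3 says that always $e\in E_A(\mathbf U)$ and $e\in E_B(\mathbf Y)$. Each end of $e$ in $G_A$ thus belongs to $\mathbf U$ with probability $1$. Since $a<1$, it lies in $K$, and hence in $I$. So $e\in E_A(I)\cap E_B(\mathbf Y)$, and $\mathbf Y$ does not fit. ∎

**Lemma 10 (splitting).** If a gate has an $(s,a,b)$-witness, one of its children has an $(s,4a,4b)$-witness on the same domain.

*Proof.* Sample $\mathbf U$ and $\mathbf Y$ independently. By monotonicity, in every outcome some child $g$ satisfies $g_A(\mathbf U)>g_B(\mathbf Y)$. Fix a child for which this has probability at least $1/2$.

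Let $\theta$ be the largest number with $\Pr[g_A(\mathbf U)\ge\theta]\ge1/4$. Then $\Pr[g_A(\mathbf U)>\theta]<1/4$. The inequality $g_A(\mathbf U)>g_B(\mathbf Y)$ implies $g_A(\mathbf U)>\theta$ or $g_B(\mathbf Y)<\theta$. Hence $\Pr[g_B(\mathbf Y)<\theta]\ge1/4$. Condition $\mathbf U$ on $g_A(\mathbf U)\ge\theta$ and $\mathbf Y$ on $g_B(\mathbf Y)<\theta$. ∎

## 5. Forgetting a large core

**Lemma 11.** Suppose $f$ has no $(6w,4\beta,4\beta)$-witness on $(\mathcal A,\mathcal B)$. Then we can delete from $\mathcal A$ a family of $\mu_A$-measure at most $2^{-w}$, and from $\mathcal B$ a family of $\mu_B$-measure at most $2^{-w}$, so that $f$ has no $(\infty,\beta,\beta)$-witness on the remaining domain.

*Proof.* Let $\Pi$ be the set of positions of $(\infty,\beta,\beta)$-witnesses for $f$ on $(\mathcal A,\mathcal B)$. We may assume $\Pi\ne\emptyset$. For each $\pi\in\Pi$, fix such a witness $\mathbf U_\pi,\mathbf Y_\pi$ and a number $\theta_\pi$ such that always
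$$f_A(\mathbf U_\pi)\ge\theta_\pi>f_B(\mathbf Y_\pi).$$

Let $\boldsymbol\pi=(\mathbf K,\mathbf I)$ have an arbitrary distribution on $\Pi$. Apply Lemma 7 to $\mathbf Z=\mathbf I$, with $K_0=\emptyset$, $s=w$ and $q=\beta$.

**Alternative (a) is impossible.** Suppose it gives $X\subseteq I^*\subseteq K^*=\operatorname{cl}(X)$. Condition $\boldsymbol\pi$ on $\mathbf I\cap K^*=I^*$. Then $\mathbf I\setminus K^*$ is $\beta$-spread. Also $K^*\subseteq\mathbf K$, because $\mathbf K$ is closed and contains $X$. Consequently every set that fits $\boldsymbol\pi$ also fits $(K^*,I^*)$.

Let $\theta$ be a median of $\theta_{\boldsymbol\pi}$. Define two mixtures:

* for $\mathbf U$, condition further on $\theta_{\boldsymbol\pi}\ge\theta$ and sample $\mathbf U_{\boldsymbol\pi}$;
* for $\mathbf Y$, condition instead on $\theta_{\boldsymbol\pi}\le\theta$ and sample $\mathbf Y_{\boldsymbol\pi}$.

Then always $f_A(\mathbf U)\ge\theta>f_B(\mathbf Y)$.

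Let $T$ be disjoint from $K^*$. For a fixed $\pi=(K,I)$, the event $T\subseteq\mathbf U_\pi$ implies $T\setminus I\subseteq\mathbf U_\pi\setminus K$, so it has probability at most $\beta^{|T\setminus I|}$. The further conditioning costs a factor of at most $2$. Summing over the possible values $T_1$ of $T\cap\mathbf I$ gives
$$\Pr[T\subseteq\mathbf U]\le\sum_{T_1\subseteq T}2\beta^{|T_1|}\beta^{|T\setminus T_1|}=2(2\beta)^{|T|}.$$
Thus $\mathbf U\setminus K^*$ is $4\beta$-spread, and likewise so is $\mathbf Y\setminus K^*$. Since $|K^*|\le6w$, this is a witness of the forbidden kind.

**The deletion.** So alternative (b) holds for every distribution on $\Pi$. Consider the finite zero-sum game in which one player chooses $(K,I)\in\Pi$, the other chooses $X\subseteq V$ with $|X|>w$, and the latter receives $(64/\beta)^{|X|}\,\mathbf 1[X\subseteq I]$. By the minimax theorem, there is a random set $\mathbf X$, always of size greater than $w$, such that
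$$\mathbb E\big[(64/\beta)^{|\mathbf X|}\,\mathbf 1[\mathbf X\subseteq I]\big]\ge1\qquad\text{for all }(K,I)\in\Pi.\tag{5}$$
Define
$$h_A(U)=\mathbb E\Big[(64/\beta)^{|\mathbf X|}\,\mathbf 1\big[\,|\mathbf X\cap V_A|\ge|\mathbf X|/2\ \text{ and }\ \mathbf X\cap V_A\subseteq U\,\big]\Big],$$
and define $h_B(Y)$ symmetrically. If $U$ and $Y$ fit the same position $(K,I)\in\Pi$, then $I\subseteq U\cup Y$. So (5) gives $h_A(U)+h_B(Y)\ge1$.

Delete every $U$ with $h_A(U)\ge1/2$ and every $Y$ with $h_B(Y)\ge1/2$. No remaining pair fits a common position of $\Pi$, so no $(\infty,\beta,\beta)$-witness remains.

Since $\mu_A$ is $p$-spread, (4) gives
$$\mathbb E_{\mu_A}[h_A]\le\mathbb E\big[(64\sqrt p/\beta)^{|\mathbf X|}\big]\le4^{-w}.$$
By Markov's inequality the deleted family has measure at most $2\cdot4^{-w}\le2^{-w}$. The same holds for $B$. ∎

## 6. Restoring spread

**Lemma 12.** Let $s\ge1$ be an integer with $72Ls\le W$. For every node $f$ and family $\mathcal A$, there is a family $\mathcal X$ with $\mu_A(\mathcal X)\le2^{-s}$ such that the following holds for all $\mathcal B$ and all $a,b\le L^{-52}$:

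> If $f$ has an $(s,a,b)$-witness on $(\mathcal A\setminus\mathcal X,\mathcal B)$, then it has an $(18Ls,\gamma,L^2b)$-witness on $(\mathcal A,\mathcal B)$.

The same statement holds with the two sides exchanged.

*Proof.* We use no property of $f_A$ and $f_B$ except that they are real-valued. The last sentence therefore follows by exchanging the sides and negating these functions.

**Step 1: the exceptional family.** Fix a position $\pi=(K,I)$ with $|K|\le s$. Let $U\in\mathcal A$ fit $\pi$. Call $U$ *regular for $\pi$* if there are a closed set $K'$ and a random set $\mathbf U'\in\mathcal A$ such that

* $K\subseteq K'\subseteq K\cup V_A$ and $|K'|\le18Ls$;
* $\mathbf U'$ always fits $\pi$ and satisfies $\mathbf U'\cap K'=U\cap K'$ and $f_A(\mathbf U')\ge f_A(U)$;
* $\mathbf U'\setminus K'$ is $\gamma$-spread.

Otherwise call $U$ *irregular for $\pi$*.

Let $\delta$ be the $\mu_A$-measure of the irregular sets, and suppose $\delta>0$. Apply Lemma 7 to $\mu_A$ conditioned on these sets, with $K_0=K$, size parameter $3Ls$, and $q=\gamma$.

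Alternative (a) is impossible. In the support of the resulting conditional distribution, a set minimising $f_A$ would be regular. So (b) holds, and some $X$ with $|X|>3Ls$ satisfies
$$(\gamma/64)^{|X|}\le p^{|X|}/\delta.$$
By (4), $\delta\le2^{-3Ls}$.

There are at most $(2M+1)^s\le2^{2Ls}$ positions with $|K|\le s$. Let $\mathcal X$ consist of the sets that are irregular for at least one of them. Then $\mu_A(\mathcal X)\le2^{-Ls}\le2^{-s}$.

**Step 2: the new core edges are spread.** Let $(K,I),\mathbf U,\mathbf Y$ be an $(s,a,b)$-witness on $(\mathcal A\setminus\mathcal X,\mathcal B)$. Each $U\in\operatorname{supp}\mathbf U$ is regular for $(K,I)$. Fix a corresponding set $K'(U)$ and put
$$D(U)=E_A(U\cap K'(U))\setminus E_A(I).$$
By sparsity, $|D(U)|\le36Ls\le W/2$. Since $U$ fits $(K,I)$,
$$D(U)\cap E_A(K)=\emptyset\qquad\text{and}\qquad D(U)\cap E_B(I)=\emptyset.\tag{6}$$

Let $F$ be contained in some $D(U)$. Let $T$ be the set of its ends in $G_A$ that lie outside $K$. Then $|T|\le W$ and $F\subseteq E_A(K\cup T)\setminus E_A(K)$, so $|F|\le4|T|$ by Lemma 6(b). Hence
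$$\Pr[F\subseteq D(\mathbf U)]\le\Pr[T\subseteq\mathbf U\setminus K]\le L^{-52|T|}\le L^{-13|F|}.$$
Thus $D(\mathbf U)$ is $L^{-13}$-spread.

**Step 3: the other side avoids one core.** Form a graph on $V_B\setminus K$ with edge set $E\setminus E_B(K)$, in which each edge keeps those of its $G_B$-ends that lie outside $K$. By Lemma 6(b), this graph satisfies the hypothesis of Lemma 8.

Let $\mathbf R$ be a $\frac12$-random subset of $V_B\setminus K$. Apply Lemma 8 to $\mathbf R$ and $D(\mathbf U)\setminus E_B(K)$. Apply Lemma 5(b) to the complement of $\mathbf R$ and $\mathbf Y\setminus K$. The two failure probabilities sum to less than $1$. So there are a set $R$, a set $U_0\in\operatorname{supp}\mathbf U$ and a random set $\mathbf Y'\in\operatorname{supp}\mathbf Y$ such that

* $R$ covers $D(U_0)\setminus E_B(K)$;
* $\mathbf Y'$ is always disjoint from $R$, and $\mathbf Y'\setminus K$ is $L^2b$-spread.

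We claim that always
$$E_B(\mathbf Y')\cap D(U_0)=\emptyset.\tag{7}$$
Let $e\in D(U_0)$. If $e\notin E_B(K)$, it has a $G_B$-end in $R$, so $e\notin E_B(\mathbf Y')$. If $e\in E_B(K)$, then $e\in E_B(\mathbf Y')$ would give $e\in E_B(I)$, contrary to (6).

**Step 4: the new witness.** Put $K'=K'(U_0)$ and $I'=I\cup(U_0\cap K')$. Let $\mathbf U'$ be given by the regularity of $U_0$.

The position has not changed on $V_B$, so $\mathbf U'$ fits $(K',I')$. Since $E_A(I')=E_A(I)\cup D(U_0)$, equation (7) shows that $\mathbf Y'$ fits it too. Outside $K'$, the two sets are $\gamma$-spread and $L^2b$-spread, respectively. Finally,
$$f_A(\mathbf U')\ge f_A(U_0)>f_B(\mathbf Y').$$
This is the required witness. ∎

## 7. Proof of Theorem 4

Call a node *inert* on a domain if it has no $(6w,\alpha,\alpha)$-witness there. An inert node stays inert when the domain shrinks. Start with the domain of all subsets of $V_A$ and $V_B$. By Lemma 9 the input variables are inert.

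Process the gates in topological order. Let $f$ be the next gate, so that its children are inert. By Lemma 10, $f$ has no $(6w,4\beta,4\beta)$-witness, because $16\beta=\alpha$. Apply Lemma 11 to get a domain $(\mathcal A,\mathcal B)$ on which
$$f\text{ has no }(\infty,\beta,\beta)\text{-witness}.\tag{8}$$

Apply Lemma 12 to $\mathcal A$ with $s=6w$, obtaining $\mathcal X_A$. Apply its symmetric version to $\mathcal B$ with $s=108Lw$, obtaining $\mathcal X_B$. Both applications are allowed because $72\cdot108\,L^2w\le W$.

Suppose $f$ had a $(6w,\alpha,\alpha)$-witness on $(\mathcal A\setminus\mathcal X_A,\mathcal B\setminus\mathcal X_B)$. The first application would give a
$$(108Lw,\ \gamma,\ L^2\alpha)\text{-witness on }(\mathcal A,\mathcal B\setminus\mathcal X_B).$$
Since $\gamma\le L^2\alpha=L^{-52}$, the second would then give a
$$(1944L^2w,\ L^2\gamma,\ \gamma)\text{-witness on }(\mathcal A,\mathcal B).$$
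As $L^2\gamma=\beta$, this contradicts (8). So $f$ is inert on $(\mathcal A\setminus\mathcal X_A,\mathcal B\setminus\mathcal X_B)$, and we continue with this domain.

Each gate costs measure at most $2\cdot2^{-w}$ on each side. If there are at most $2^{w-3}$ gates, we delete measure at most $1/4$ on each side in total.

Let $\mathbf U$ be $\mu_A$ conditioned on surviving and on $E_A(\mathbf U)$ being accepted. Let $\mathbf Y$ be $\mu_B$ conditioned on surviving and on $E\setminus E_B(\mathbf Y)$ being rejected. Both events have probability at least $1/4$, so both sets are $4p$-spread. Every set fits the position $(\emptyset,\emptyset)$. Thus the output has a $(0,4p,4p)$-witness on the final domain. Since $4p\le\alpha$, it is not inert, a contradiction. ∎

## 8. Applications

For large $n$, set
$$M=n^2,\quad L=\lceil\log M\rceil,\quad m=L^{110},\quad d=m^4,\quad\kappa=\lfloor n/m\rfloor,\quad W=\Big\lfloor\frac n{100d^2}\Big\rfloor.$$
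With these parameters, the bound in Theorem 4 is
$$S(n)=2^{\Omega(n/\log^{882}n)}.$$
Fix $\kappa$ disjoint blocks of size $m$ in $[n]$. A *transversal* consists of one vertex from each block. A uniformly random transversal is $1/m$-spread.

**Lemma 13.** Each of the following random graphs on $[n]$ is $W$-sparse with probability at least $0.9$:

* the binomial random graph $G(n,d/n)$;
* the graph with $dn$ edges whose ends are all chosen uniformly and independently.

*Proof.* In both models, the number of edges spanned by a fixed $s$-set is binomial with mean at most $ds^2/n$. It is at least $2s$ with probability at most $(eds/2n)^{2s}$. The failure probability is therefore at most
$$\sum_{s=1}^W\Big(\frac{en}s\Big)^s\Big(\frac{eds}{2n}\Big)^{2s}=\sum_{s=1}^W\Big(\frac{e^3d^2s}{4n}\Big)^s\le\sum_{s\ge1}0.06^s<0.1.\qquad∎$$

### 8.1 Clique

We use the Lovász function [Lov79]. For a simple graph $Y$ on $[n]$, $\vartheta(Y)$ is the minimum largest eigenvalue of a symmetric matrix whose $(i,j)$ entry is $1$ whenever $i=j$ or $ij\notin Y$. Put $t(H)=\vartheta(\overline H)$. Then $t(H)$ is at least the clique number of $H$, and it does not decrease when edges are added to $H$.

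Given a simple graph $G$ on $[n]$ with edge set $E$, and $Z\subseteq E$, let $H_Z$ be the complete graph with the edges of $E\setminus Z$ removed.

**Proposition 14.** For large $n$ there is a simple graph $G$ on $[n]$, with at most $dn$ edges, that has the following property. Suppose a monotone real circuit accepts $Z$ whenever some transversal is a clique of $H_Z$, and rejects $Z$ whenever $t(H_Z)\le\kappa-3$. Then its size is at least $S(n)$.

*Proof.* Choose $G\sim G(n,d/n)$, and let $\mathbf Y$ be a $(1/m)$-random subset of its edges. Over both choices, $\mathbf Y\sim G(n,\rho)$ with $\rho=m^3/n$.

Let $\mathbf A$ be the adjacency matrix of $\mathbf Y$, and let $J$ be the all-ones matrix. The matrix
$$J-\mathbf A/\rho=\mathrm{Id}-(\mathbf A-\mathbb E\mathbf A)/\rho$$
is feasible in the definition of $\vartheta(\mathbf Y)$. The matrix $\mathbf A-\mathbb E\mathbf A$ is a sum of independent centred symmetric matrices of norm at most $1$, and the sum of their expected squares has norm at most $\rho n=m^3$. The matrix Bernstein inequality [Tro12, Theorem 1.4] gives
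$$\Pr\big[\|\mathbf A-\mathbb E\mathbf A\|\ge u\big]\le2n\exp\Big(-\frac{u^2}{2m^3+2u/3}\Big).$$
Take $u=m^{7/4}$. With probability $1-o(1)$,
$$\vartheta(\mathbf Y)\le1+nm^{-5/4}\le\kappa-3.$$

Also, $G$ has at most $dn$ edges with probability $1-o(1)$. By Lemma 13 and Markov's inequality, we can therefore fix a $W$-sparse $G$ with at most $dn$ edges for which $\Pr[\vartheta(\mathbf Y)\le\kappa-3]\ge1/2$.

Apply Theorem 4 with $G_A=G$ and with $\mu_A$ uniform on transversals. Let $G_B$ have vertex set $E$, with edge $e$ a loop at vertex $e$. This graph is $W$-sparse and has $E_B(Y)=Y$. Let $\mu_B$ be the law of $\mathbf Y$. The circuit accepts $E_A(U)$ for every transversal $U$. For $Z=E\setminus\mathbf Y$ we have $t(H_Z)=\vartheta(\mathbf Y)$, so it rejects this input with probability at least $1/2$. ∎

*Proof of Theorem 2.* Take a circuit for $\kappa$-Clique on $[n]$ and fix the pairs outside $G$ to $1$. The result satisfies the hypothesis of Proposition 14, so it has size at least $S(n)$.

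Now consider $k$-Clique on at least $2k$ vertices, with $k$ large. Use the preceding construction with $n=k$. Add $k-\kappa$ vertices adjacent to each other and to all of $[k]$, and leave the remaining vertices isolated. This restricts $k$-Clique to $\kappa$-Clique on $[k]$, and gives the bound $S(k)$. ∎

### 8.2 A function in P

*Proof of Theorem 1.* We first round $t$ monotonically, following Tardos [Tar88]. By [GLS81], a deterministic polynomial-time algorithm computes a rational $\tilde t(H)$ within $1/(2n^2)$ of $t(H)$. Let $|H|$ be the number of edges of $H$, and define
$$\tau(H)=1\iff\tilde t(H)+|H|/n^2\ge\kappa-1.$$
Adding an edge decreases $\tilde t$ by at most $1/n^2$, so $\tau$ is monotone. It equals $1$ if $H$ has a $\kappa$-clique, and $0$ if $t(H)\le\kappa-3$.

To avoid constructing $G$, we make its description part of the input. The input consists of $dn$ records. Each record holds a bit $z_i$ and two vertex names of $\lceil\log n\rceil$ bits each. Every bit of a name is represented by a pair of input bits, either $01$ or $10$. The input length is
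$$N=dn(4\lceil\log n\rceil+1)=\Theta(n\log^{441}n).$$
Define $F_N$ by the first applicable rule:

1. If some pair is $00$, output $0$.
2. If some pair is $11$, output $1$.
3. Start from the complete graph on $[n]$. For each record that has $z_i=0$ and names two distinct vertices of $[n]$, delete the edge between them. Output $\tau$ of the resulting graph.

This function is computable in polynomial time. To check monotonicity, let $x\le x'$ and $F_N(x)=1$. Then neither input has a pair $00$. If $x'$ has a pair $11$, it is accepted. Otherwise $x$ and $x'$ hold the same names, and $x'$ is accepted because $\tau$ is monotone.

Fix the names to list the edges of the graph $G$ of Proposition 14, and set $z_i=1$ in unused records. The restricted function is $Z\mapsto\tau(H_Z)$. It requires size $S(n)=2^{\Omega(N/\log^{1323}N)}$. For other input lengths, use the largest $n$ that fits and ignore the extra bits. ∎

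### 8.3 Cutting planes

We use Pudlák's interpolation theorem [Pud97]. Let $A(z,u)$ and $B(z,y)$ be CNF formulas that share only the variables $z$, and suppose these occur only positively in $A$. A cutting planes refutation of $A\wedge B$ then yields a monotone real circuit that accepts every $z$ for which $A(z,\cdot)$ is satisfiable and rejects every $z$ for which $B(z,\cdot)$ is satisfiable. The circuit has size polynomial in the number of lines and the size of the formula.

*Proof of Theorem 3.* Let $E=[dn]$. For each $e\in E$, choose $a_e,a'_e,b_e,b'_e\in[n]$ uniformly and independently. Give $e$ the ends $a_e,a'_e$ in $G_A$ and the ends $b_e,b'_e$ in $G_B$. By Lemma 13, both graphs are $W$-sparse with probability at least $0.8$.

For fixed transversals $U$ and $Y$, each $e$ lies in $E_A(U)\cap E_B(Y)$ independently with probability $(\kappa/n)^4\ge1/(2d)$. So this intersection is empty with probability at most $\exp(-n/2)$. There are $m^{2\kappa}=\exp(o(n))$ pairs of transversals. Hence we can fix two $W$-sparse graphs for which the intersection is never empty.

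With $Q$ ranging over the blocks, let
$$A=\bigwedge_{Q}\Big(\bigvee_{v\in Q}u_v\Big)\wedge\bigwedge_{e\in E}\big(\neg u_{a_e}\vee\neg u_{a'_e}\vee z_e\big),$$
$$B=\bigwedge_{Q}\Big(\bigvee_{v\in Q}y_v\Big)\wedge\bigwedge_{e\in E}\big(\neg y_{b_e}\vee\neg y_{b'_e}\vee\neg z_e\big).$$
Split each block clause into clauses of width at most three, using fresh variables in the standard way. The resulting 3-CNF has $O(dn)$ variables and clauses.

It is unsatisfiable. In a satisfying assignment, the true variables $u_v$ and $y_v$ would contain transversals $U$ and $Y$. An edge $e\in E_A(U)\cap E_B(Y)$ would then force $z_e$ to be both true and false.

For all transversals $U$ and $Y$, the formula $A$ is satisfiable at $z=E_A(U)$, and $B$ is satisfiable at $z=E\setminus E_B(Y)$. By Theorem 4, every interpolating circuit has size at least $S(n)$. So every refutation has $S(n)^{\Omega(1)}$ lines. Choosing $n=\Theta(N/\log^{440}N)$ completes the proof. ∎

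## 9. A limit of the criterion

Theorem 4 is false for constant spread, as the following standard example shows. Let $E$ consist of $t^t$ disjoint groups of size $t$, and let both graphs have one loop at each vertex. Let $\mathbf U$ be a uniformly random group, and let $\mathbf Y$ contain one independent uniformly random element of each group. Both sets are $1/t$-spread, where $t\sim\log|E|/\log\log|E|$. Yet the linear-size DNF "some group is entirely present" accepts $\mathbf U$ and rejects $E\setminus\mathbf Y$.

So a version of the criterion with constant parameters would need a stronger hypothesis than spread. Whether some explicit function requires monotone circuits of size $2^{\Omega(N)}$ remains open.
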